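\documentclass[12pt]{amsart}

\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}
\usepackage{microtype}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\Z}{\mathcal Z}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title[On embeddability of absolute retracts]
{On embeddability of absolute retracts}
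\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Borsuk asked whether every $n$-dimensional compact absolute retract embeds
in $\R^{2n}$.  This holds for $n=1$ and for polyhedra, and Melikhov and
Shchepin proved it for $n\ge4$ when all the local cohomology groups
$H^{n+1}(X,X-x)$ vanish.  We show that the answer is negative for every
$n\ge2$.  Our counterexamples are polyhedra away from one point, and they
embed in no $2n$-manifold.  We also identify the local algebra responsible for
the failure.  For $n\ge4$, an $n$-dimensional compact absolute retract embeds
in $\R^{2n}$ whenever the groups $H^{n+1}(X,X-x)$ have no $2$-torsion, and every
local homology group excluded by this hypothesis gives rise to a counterexample.
Finally, an inverse limit yields an $n$-dimensional absolute retract in which
no nonempty open set embeds in $\R^{2n}$.
\end{abstract}

\maketitle

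\section{Introduction}

This paper studies an embedding problem in the theory of retracts.  A
compact metric space is an \emph{absolute retract} (AR) if it is a retract of
every metric space containing it.  In finite dimensions, the compact ARs are
exactly the compacta that are contractible and locally contractible
\cite{Bor67}.

By the Menger--N\"obeling theorem, every $n$-dimensional compactum embeds in
$\R^{2n+1}$.  Van Kampen \cite{vK33} and Flores \cite{Fl35} found
$n$-dimensional polyhedra that do not embed in $\R^{2n}$.  A contractible
compact $n$-polyhedron, however, always embeds in $\R^{2n}$.  For $n\ge3$ this
follows from the completeness of van Kampen's obstruction \cite{Sh57,Wu65};
for $n=2$ see \cite{Kr91}.  The one-dimensional compact ARs are the dendrites,
and all of them are planar.  These facts suggest the following question,
known as Borsuk's problem; see \cite{MS06} and \cite[Section~1A]{Mel09}.

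\begin{question}[Borsuk]\label{q:borsuk}
Does every $n$-dimensional compact AR embed in $\R^{2n}$?
\end{question}

Contractibility without local contractibility is not enough
\cite{RSS95,RS01}.  The closest earlier work on Question~\ref{q:borsuk} is
that of Melikhov and Shchepin \cite{MS06}.  A compactum \emph{quasi-embeds} in
$\R^m$ if it admits maps to $\R^m$ with arbitrarily small point inverses.  For
each $n\ge2$ they constructed an $n$-dimensional absolute neighborhood retract
(ANR), not an AR, that quasi-embeds but does not embed in $\R^{2n}$.  The same
methods give an $n$-dimensional AR with non-isotopic embeddings in $\R^{2n+1}$;
see \cite[Section~1A]{Mel09}.  They also proved a positive result.

\begin{theorem}[Melikhov--Shchepin \cite{MS06}]\label{thm:MS-local}
An $n$-dimensional compactum $X$, where $n\ge4$, embeds in $\R^{2n}$ if
$H^n(X)=0$ and $H^{n+1}(X,X-x)=0$ for every $x\in X$.
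\end{theorem}

Later Melikhov and Zaj\k{a}c \cite{MZ13} found a $2$-dimensional AR that embeds in
no product of two dendrites, which rules out one natural route to an embedding
in $\R^4$.  To our knowledge, Question~\ref{q:borsuk} has remained open for
every $n\ge2$.  We answer it in all of these dimensions.  Write $I=[-1,1]$.

\begin{theorem}\label{thm:main}
For every $n\ge2$ there are an $n$-dimensional compact AR $X$ and a point
$p\in X$ such that
\begin{enumerate}[(1)]
\item no neighborhood of $p$ embeds in $\R^{2n}$, so $X$ embeds in no
$2n$-manifold;
\item $X\times I^k$ does not embed in $\R^{2n+k}$ for any $k\ge0$; and
\item $X-p$ is a locally compact polyhedron, and $X$ quasi-embeds in
$\R^{2n}$.
\end{enumerate}
\end{theorem}

Our second result determines how far the local hypothesis of
Theorem~\ref{thm:MS-local} can be relaxed.  If $X$ is an $n$-dimensional compact
AR, then $A=H_n(X,X-x)$ is countable and torsion-free, and
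$H^{n+1}(X,X-x)\cong\Ext(A,\ZZ)$.  Only the $2$-torsion of this group matters.

\begin{theorem}\label{thm:local}
\leavevmode
\begin{enumerate}[(i)]
\item Let $X$ be an $n$-dimensional compact AR, $n\ge4$.  If none of the groups
$H^{n+1}(X,X-x)$, $x\in X$, has an element of order two, then $X$ embeds in
$\R^{2n}$.
\item Let $n\ge2$, and let $A$ be any countable torsion-free abelian group for
which $\Ext(A,\ZZ)$ has an element of order two.  Then the pair $(X,p)$ in
Theorem~\ref{thm:main} can be chosen with
\[
 H_n(X,X-p)\cong(\ZZ\oplus A)^{2^n}.
\]
\end{enumerate}
\end{theorem}

For example, when $n\ge4$, local homology groups that are sums of copies of
$\ZZ$ and $\ZZ[\frac12]$ never obstruct embedding in $\R^{2n}$.  Sums of copies of
$\ZZ$ and $\ZZ[\frac13]$ can.  The failure can also be made to occur at every
point.

\begin{theorem}\label{thm:everywhere}
For every $n\ge2$ there is an $n$-dimensional compact AR in which no nonempty
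open subset embeds in $\R^{2n}$.
\end{theorem}

The construction resembles Gu's examples of
$\Z$-compactifiable manifolds that are not pseudo-collarable
\cite[Section~4]{Gu26}.  There an infinite stack of blocks is given deformation
retractions that respect fixed markings of the faces.  The stack is then
compactified so that the tracks of late retractions are small.  The result is
an ANR, although the algebra at infinity remains wild.  In our construction
each block retracts onto its outgoing face.  The compactification then needs
only one point, and the control on tracks is elementary.  The inverse-limit
form of the argument, \cite[Proposition~4.1]{Gu26}, is used for
Theorem~\ref{thm:everywhere}.  Compactified mapping telescopes are classical,
and the idea that infinite divisibility can obstruct the embedding of an ANR
belongs to \cite{MS06}.  The new ingredient here is the design of the blocks.

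In the simplest case the obstruction works as follows.  The space $X$ contains
the cone over the $(n-1)$-dimensional van Kampen--Flores complex $K$.  An
embedding of $X$ in $\R^{2n}$ would assign an odd integer $w$ to this cone.  It
would also assign a linking number $\ell(f)$ to each map $f$ from $K$ into the
complement of the cone.  This number depends linearly on the map induced by $f$
in homology, and it equals $w$ when $f$ is a parallel copy of a cross-section of
the cone.  The blocks provide maps $b_0,b_1,\dots$ such that $b_i$ is
homologous to a parallel copy plus $3b_{i+1}$.  Hence
\[
 w+2\ell(b_i)=3\bigl(w+2\ell(b_{i+1})\bigr),
\]
and the odd integer $w+2\ell(b_0)$ would be divisible by every power of three.

The nonembedding proofs use only singular homology and Borsuk's antipodal
theorem.  Theorem~\ref{thm:local}(i) also relies on the embedding criterion of
\cite{MS06}, which is the source of the restriction $n\ge4$.

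Section~2 collects the facts we need about ANRs, deleted products, the complex
$K$, and abelian groups.  Section~3 gives a criterion for nonembeddability and
proves Theorem~\ref{thm:local}(i).  Section~4 constructs the examples and proves
Theorems~\ref{thm:main}, \ref{thm:local}(ii), and~\ref{thm:everywhere}.
Section~5 states two remaining problems.

\section{Preliminaries}\label{sec:preliminaries}

\subsection{ANRs and top-dimensional homology}

Our ANRs are separable and metrizable.  Homology is singular, with integer
coefficients unless others are shown.  Cohomology is \v Cech cohomology, which
agrees with singular cohomology on pairs of open subsets of an ANR.  An ANR has
the homotopy type of a countable complex, so its homology groups are countable.

We use Hanner's criterion \cite{Han51} in the following form.  A compactum $Y$
is an ANR if, for every $\epsilon>0$, its identity is homotopic, with tracks of
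diameter less than $\epsilon$, to a map that factors through a compact ANR.  A
contractible ANR is an AR.  See \cite{Bor67} for the theory of retracts and
\cite{En78} for dimension theory.  The next lemma is standard.

\begin{lemma}\label{lem:top}
Let $W$ be an ANR of dimension at most $d$, and let $G$ be an abelian group.
\begin{enumerate}[(i)]
\item If $V\subseteq W$ is open, then $H_i(W,V;G)=0$ for $i>d$.
\item If $F\subseteq W$ is compact, then the restriction map
\[
 H_d(W,W-F;G)\longrightarrow\prod_{x\in F}H_d(W,W-x;G)
\]
is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
A class in $H_i(W,V;G)$ is carried by a compact pair $(Q,Q_0)$ with
$Q_0\subseteq V$.  Since $W$ is an ANR, the inclusion of $Q$ is homotopic, with
arbitrarily small tracks, to a composite
$Q\xrightarrow{\alpha}N\xrightarrow{\beta}W$, where $N$ is the nerve of a fine
finite cover of $Q$.  We may take $\dim N\le d$, and we may assume that the
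tracks of $Q_0$ stay in $V$.  After subdivision, the union $N_0$ of the closed
simplices meeting $\alpha(Q_0)$ lies in $\beta^{-1}(V)$.  The class therefore
comes from $H_i(N,N_0;G)$, which is zero for $i>d$.

For (ii), let $z$ be in the kernel.  Singular chains have compact support, so
each $x\in F$ has a compact neighborhood $F_x$ in $F$ such that $z$ vanishes in
$H_d(W,W-F_x;G)$.  For compact sets $F'$ and $F''$, part (i) and the
Mayer--Vietoris sequence show that
\[
 H_d(W,W-(F'\cup F'');G)\longrightarrow
 H_d(W,W-F';G)\oplus H_d(W,W-F'';G)
\]
is injective.  Induction over a finite cover of $F$ by sets $F_x$ gives $z=0$.
\end{proof}

Let $X$ be an $n$-dimensional compact ANR, and put $A_x=H_n(X,X-x)$.  By
Lemma~\ref{lem:top}(i), $H_{n+1}(X,X-x;G)=0$ for every $G$.  The universal
coefficient theorems then show that $A_x$ is torsion-free and that
\begin{equation}\label{eq:ext}
 H^{n+1}(X,X-x)\cong\Ext(A_x,\ZZ).
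\end{equation}
The K\"unneth formula gives
\begin{equation}\label{eq:kunneth}
 H_{2n}\bigl(X\times X,\,X\times X-(x,x)\bigr)\cong A_x\otimes A_x.
\end{equation}

\subsection{Deleted products and the van Kampen class}

The \emph{deleted product} of a space $X$ is
\[
 \widetilde X=\{(x,y)\in X\times X:x\ne y\},
\]
with the free involution $\tau(x,y)=(y,x)$.  Spheres carry the antipodal
involution.  An embedding $j:X\to\R^m$ determines an equivariant map
\begin{equation}\label{eq:gauss}
 \widetilde X\longrightarrow S^{m-1},
 \qquad
 (x,y)\longmapsto\frac{j(x)-j(y)}{\|j(x)-j(y)\|}.
\end{equation}
Borsuk's antipodal theorem says that every equivariant self-map of $S^{m-1}$
has odd degree \cite[Proposition~2B.6]{Ha02}.

Suppose that $X$ is an $n$-dimensional compactum.  The double cover
$\widetilde X\to\widetilde X/\tau$ is classified by a map to $\R P^\infty$.  The
\emph{van Kampen class}
\[
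 \vartheta(X)\in H^{2n}(\widetilde X/\tau)
\]
is the pullback of the generator of $H^{2n}(\R P^\infty)\cong\ZZ/2$.
Equivalently, it is the $2n$-th power of the twisted Euler class of the cover.
In particular, $2\vartheta(X)=0$.

\begin{theorem}[Embedding criterion \cite{MS06}]\label{thm:MS-criterion}
An $n$-dimensional compactum $X$, where $n\ge4$, embeds in $\R^{2n}$ if and only
if $\vartheta(X)=0$.
\end{theorem}

\subsection{The van Kampen--Flores complex}

Fix $n\ge2$.  Let $cK\subset(\R^3)^n$ consist of the vectors $y$ that have
nonnegative coordinates, have at most one nonzero coordinate in each factor
$\R^3$, and have coordinate sum $|y|\le1$.  Put
\[
 K=\{y\in cK:|y|=1\}.
\]
Then $cK$ is the cone over $K$ with vertex $0$, and $K$ is the join of $n$
three-point sets.  Thus $K$ is an $(n-1)$-dimensional polyhedron with the homotopy
type of a wedge of $2^n$ spheres of dimension $n-1$.  We write
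\[
 H=H_{n-1}(K)\cong\ZZ^{2^n}.
\]
The following lemma is a form of the construction of Flores \cite{Fl35}.

\begin{lemma}\label{lem:flores}
There is a map $\Theta:D^{2n}\to cK$ such that, for every $u\in S^{2n-1}$,
\begin{enumerate}[(a)]
\item at least one of $\Theta(u)$ and $\Theta(-u)$ lies in $K$; and
\item no coordinate is nonzero in both $\Theta(u)$ and $\Theta(-u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $\R^2$ with the plane $u_1+u_2+u_3=0$ in $\R^3$.  Let $\mu(u)$ be the
median of the three coordinates, and define $\theta:\R^2\to\R^3$ by
\[
 \theta(u)_j=\max\{u_j-\mu(u),0\}.
\]
This map is continuous and positively homogeneous, and $\theta(u)$ has at most
one nonzero coordinate.  Since $\mu(-u)=-\mu(u)$, no coordinate is nonzero in both
$\theta(u)$ and $\theta(-u)$.  These two vectors vanish simultaneously only when
$u=0$.

Let $\theta^n:\R^{2n}\to(\R^3)^n$ be the product map.  Set $\Theta(0)=0$ and
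\[
 \Theta(u)=\frac{\|u\|\,\theta^n(u)}
 {\max\{|\theta^n(u)|,|\theta^n(-u)|\}}
 \qquad(0<\|u\|\le1).
\]
We have $|\Theta(u)|\le\|u\|$, so $\Theta$ is continuous and takes values in $cK$.
Properties (a) and (b) follow from the formula.
\end{proof}

\subsection{Abelian groups}

For an abelian group $A$, let $A^\flat$ be the intersection of the kernels of
all homomorphisms $A\to\ZZ$.  Every homomorphism $A\to B$ sends $A^\flat$ into
$B^\flat$.

\begin{lemma}\label{lem:groups}
For a countable abelian group $A$, the following are equivalent:
\begin{enumerate}[(a)]
\item $A^\flat\subseteq2A$;
\item $A$ is the direct sum of a free abelian group and a $2$-divisible group;
\item $\Ext(A,\ZZ)$ has no element of order two.
\end{enumerate}
\end{lemma}

\begin{proof}
The quotient $A/A^\flat$ is a countable subgroup of a product of copies of
$\ZZ$, so it is free \cite[Section~19]{Fu70}.  Hence $A^\flat$ is a direct summand
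with free complement.  Under (a) this summand is $2$-divisible, which gives (b).

By the exact sequence
\[
 \Hom(A,\ZZ)\longrightarrow\Hom(A,\ZZ/2)\longrightarrow
 \Ext(A,\ZZ)\xrightarrow{\ 2\ }\Ext(A,\ZZ),
\]
condition (c) says that every homomorphism $A\to\ZZ/2$ lifts to $\ZZ$.  This
follows from (b).  It implies in turn that every homomorphism $A\to\ZZ/2$ kills
$A^\flat$, which is (a).
\end{proof}

\begin{definition}\label{def:marked}
A \emph{marked group} is a pair $(E,e)$, where $E$ is a countable torsion-free
abelian group, $e\in E$ is nonzero, and $E/\ZZ e$ is torsion-free.  It is
\emph{even} if every homomorphism $E\to\ZZ$ takes an even value on $e$.
\end{definition}

\begin{lemma}\label{lem:even}
Let $A$ be a countable torsion-free abelian group, and let $a\in A^\flat-2A$.
Then $E=\ZZ\oplus A$, with $e=(2,a)$, is an even marked group.
\end{lemma}

\begin{proof}
Every homomorphism $f:E\to\ZZ$ satisfies $f(e)=2f(1,0)$.  To see that $E/\ZZ e$ is
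torsion-free, suppose $qx=me$ with $x\in E$, $m\in\ZZ$, and $q$ prime.  If $q$ did not
divide $m$, the first coordinate would force $q=2$.  The second would then give
$ma\in2A$ with $m$ odd, and so $a\in2A$.  Therefore $q$ divides $m$, and
$x=(m/q)e$.
\end{proof}

\begin{example}\label{ex:triadic}
Take $A=\ZZ[\frac13]$ and $a=1$.  Then $E$ is the increasing union of the groups
$E_i=\ZZ\oplus3^{-i}\ZZ$.  The group $E_i$ has the basis
\[
 e=(2,1),\qquad e_{i,1}=\bigl(-1,\tfrac12(3^{-i}-1)\bigr),
\]
and $e_{i,1}=e+3e_{i+1,1}$.  This is the case described in the introduction.  It
is the only case needed for Theorem~\ref{thm:main}.
\end{example}

\section{Embedding criteria}\label{sec:criteria}

\subsection{The obstruction carried by a marked group}

We begin with the nonembedding criterion.  It is phrased so that it survives
multiplication by an interval.

\begin{definition}
Let $d\ge1$.  A space $X$ \emph{carries} the marked group $(E,e)$ \emph{in degree
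$d$} if there are an equivariant map $\sigma:S^d\to\widetilde X$ and a
homomorphism $\Lambda:E\to H_d(\widetilde X)$ with $\Lambda(e)=\sigma_*[S^d]$.
\end{definition}

\begin{proposition}\label{prop:obstruction}
Suppose that $X$ carries an even marked group $(E,e)$ in degree $d$.
\begin{enumerate}[(i)]
\item There is no equivariant map $\widetilde X\to S^d$.  In particular, $X$ does
not embed in $\R^{d+1}$.
\item If $X$ is contractible, then $X\times I$ carries $(E,e)$ in degree $d+1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose $F:\widetilde X\to S^d$ is equivariant.  The homomorphism
$F_*\Lambda:E\to H_d(S^d)=\ZZ$ sends $e$ to the degree of $F\sigma$.  That degree is
odd by the antipodal theorem, contradicting evenness.  The second assertion of
(i) follows from \eqref{eq:gauss}.

For (ii), let $\gamma_t:X\to X$ be a homotopy with $\gamma_0=\id_X$ and $\gamma_1$
constant.  Let $S\widetilde X$ be the unreduced suspension, parametrized by
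$t\in I$, with the involution $(x,y,t)\mapsto(y,x,-t)$.  The formula
\[
 J(x,y,t)=\bigl((\gamma_{|t|}(x),t),\,(\gamma_{|t|}(y),-t)\bigr)
\]
defines an equivariant map $J:S\widetilde X\to\widetilde{X\times I}$.  Indeed, the two
points on the right differ in the first coordinate if $t=0$ and in the second
otherwise, and they do not depend on $(x,y)$ when $t=\pm1$.  The suspension of
$\sigma$, followed by $J$, is an equivariant map from $S^{d+1}$.  The required
homomorphism is the composite of $\Lambda$, the suspension isomorphism
$H_d(\widetilde X)\cong H_{d+1}(S\widetilde X)$, and $J_*$.
\end{proof}

\subsection{The local criterion}

In the opposite direction, $2$-torsion in the group containing the van Kampen
class can always be traced to a single point of $X$.

\begin{proposition}\label{prop:no-torsion}
Let $X$ be an $n$-dimensional compact AR, $n\ge2$, such that no group
$H^{n+1}(X,X-x)$ has an element of order two.  Then
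$H^{2n}(\widetilde X/\tau)$ has no element of order two.
\end{proposition}

\begin{proof}
Put $W=X\times X$ and $M=\widetilde X/\tau$.  Both are ANRs of dimension at most
$2n$, and $W$ is contractible.  Hence
\begin{equation}\label{eq:shift}
 H_i(\widetilde X;G)\cong H_{i+1}(W,\widetilde X;G)\qquad(i\ge1).
\end{equation}
By Lemma~\ref{lem:top}(i), the groups $H_{2n}(\widetilde X;\ZZ/2)$ and
$H_{2n+1}(M;\ZZ/2)$ vanish.  The transfer sequence of the double cover
\cite[Section~2.B]{Ha02} contains the exact segments
\[
 H_{i+1}(M;\ZZ/2)\longrightarrow H_i(M;\ZZ/2)
 \xrightarrow{\ \mathrm{tr}\ }H_i(\widetilde X;\ZZ/2).
\]
The segment with $i=2n$ gives $H_{2n}(M;\ZZ/2)=0$.  The segment with $i=2n-1$
then shows that the mod $2$ transfer is injective in degree $2n-1$.

For $x\in X$ and $G=\ZZ$ or $\ZZ/2$, let
\[
 r_x:H_{2n-1}(M;G)\longrightarrow H_{2n}(W,W-(x,x);G)
\]
be the transfer, followed by \eqref{eq:shift} and by restriction.  These maps
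commute with reduction mod $2$.  Apply Lemma~\ref{lem:top}(ii) to the diagonal of
$W$.  Together with the preceding paragraph, it shows that a mod $2$ class killed
by every $r_x$ is zero.

Now put $B=H_{2n-1}(M)$, and let $b\in B^\flat$.  By \eqref{eq:kunneth}, we may regard
$r_x(b)$ as an element of $(A_x\otimes A_x)^\flat$.  By \eqref{eq:ext} and
Lemma~\ref{lem:groups}, the group $A_x$ is the sum of a free abelian group and a
$2$-divisible group.  The same is then true of $A_x\otimes A_x$, so the lemma
shows that $r_x(b)$ is divisible by $2$.  This holds for every $x$.  Therefore
the mod $2$ reduction of $b$ is zero, and $b\in2B$.

Thus $B^\flat\subseteq2B$, and $\Ext(B,\ZZ)$ has no element of order two by
Lemma~\ref{lem:groups}.  The quotient of $H^{2n}(M)$ by its subgroup $\Ext(B,\ZZ)$
is the torsion-free group $\Hom(H_{2n}(M),\ZZ)$.  The conclusion follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}(i)]
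Since $2\vartheta(X)=0$, Proposition~\ref{prop:no-torsion} gives $\vartheta(X)=0$.
Apply Theorem~\ref{thm:MS-criterion}.
\end{proof}

\begin{remark}\label{rem:zset}
Suppose that an $n$-dimensional compact AR is a $\Z$-compactification of a
polyhedron.  Its local cohomology in degree $n+1$ vanishes at the polyhedral
points, and all its local cohomology vanishes at the points of the $\Z$-set.  For
$n\ge4$ it therefore embeds in $\R^{2n}$, already by Theorem~\ref{thm:MS-local}.
Blocks that retract inward, as in \cite{Gu26}, produce $\Z$-compactifications.
For this reason the blocks in the next section retract outward.
\end{remark}

\section{Nonembeddable examples}\label{sec:examples}

Throughout this section, $n\ge2$ and $(E,e)$ is an even marked group.  We
construct an $n$-dimensional compact AR that carries $(E,e)$ in degree $2n-1$.

\subsection{The blocks and their compactification}

Evenness implies $E\ne\ZZ e$.  Write $E$ as the union of finitely generated
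subgroups
\[
 \ZZ e\subsetneq E_0\subseteq E_1\subseteq\cdots .
\]
Each $E_i/\ZZ e$ is finitely generated and torsion-free, so $E_i$ has a basis
\[
 e=e_{i,0},\ e_{i,1},\dots,e_{i,r_i},\qquad r_i\ge1.
\]
Define integers $m^i_{jl}$ by
\begin{equation}\label{eq:matrix}
 e_{i,j}=\sum_{l=0}^{r_{i+1}}m^i_{jl}\,e_{i+1,l}\qquad(1\le j\le r_i).
\end{equation}

Fix a vertex $v\in K$.  For $r\ge1$, join copies of $K$ along an arc by setting
\[
 L_r=\bigl(K\times\{0,1,\dots,r\}\bigr)\cup\bigl(\{v\}\times[0,r]\bigr),
 \qquad
 L_r^+=L_r\cap\bigl(K\times[1,r]\bigr).
\]
These polyhedra have dimension $n-1$, because $n\ge2$.  For $z\in H$, let
$z^{(j)}$ denote the corresponding homology class of $K\times\{j\}$.

The space $L_r^+$, based at $(v,1)$, has the pointed homotopy type of a wedge of
$(n-1)$-spheres, and $H_{n-1}(L_r^+)\cong H^r$.  Every homomorphism between the
groups $H_{n-1}$ of two such wedges is induced by a pointed map.  We may
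therefore choose a pointed PL map $g_i:L_{r_i}^+\to L_{r_{i+1}+1}^+$ with
\begin{equation}\label{eq:g}
 (g_i)_*z^{(j)}=\sum_{l=0}^{r_{i+1}}m^i_{jl}\,z^{(l+1)}
 \qquad(z\in H,\ 1\le j\le r_i).
\end{equation}
Extend it by the identity on $(K\times\{0\})\cup(\{v\}\times[0,1])$ to a map
\[
 g_i:L_{r_i}\longrightarrow L_{r_{i+1}+1}.
\]
Also define
\[
 h_i:L_{r_{i+1}+1}\longrightarrow L_{r_{i+1}},
 \qquad h_i(y,s)=\bigl(y,\max\{s-1,0\}\bigr).
\]
Thus $h_i$ identifies $K\times\{1\}$ with $K\times\{0\}$ point by point, and it shifts
the remaining copies of $K$ down by one.

The $i$-th \emph{block} is the mapping cylinder of $g_i$ followed by the mapping
cylinder of $h_i$.  Stacking the blocks gives the direct mapping telescope $T$ of
the sequence
\[
 L_{r_0}\xrightarrow{g_0}L_{r_1+1}\xrightarrow{h_0}
 L_{r_1}\xrightarrow{g_1}L_{r_2+1}\xrightarrow{h_1}\cdots .
\]
Let $\eta:T\to[0,\infty)$ be the height function.  It is proper, the level at
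height $2i$ is $L_{r_i}$, and the level at height $2i+1$ is $L_{r_{i+1}+1}$.  The
mapping cylinder of a simplicial map can be triangulated compatibly with its two
ends, and it then collapses to its target \cite{Wh39,Co67}.  Hence $T$ is a locally
compact $n$-dimensional polyhedron.  Let
\[
 X=T\cup\{p\}
\]
be its one-point compactification, and put $\eta(p)=\infty$.

Moving forward at unit speed along the cylinder lines defines a semiflow
$\varphi_t:T\to T$, $0\le t<\infty$.  Extend it by $\varphi_t(p)=p$ and
$\varphi_\infty(X)=\{p\}$.  Since $\eta(\varphi_t(x))=\eta(x)+t$, the resulting map
$X\times[0,\infty]\to X$ is continuous.

\begin{proposition}\label{prop:ar}
The space $X$ is an $n$-dimensional compact AR that quasi-embeds in $\R^{2n}$, and
$H_n(X,X-p)\cong E^{2^n}$.
\end{proposition}

\begin{proof}
The space $X$ is compact and metrizable, and $\dim X=n$ by the countable sum
theorem.  The sets $X_k=\eta^{-1}[k,\infty]$, $k=0,1,\dots$, form a neighborhood
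basis at $p$, and the semiflow contracts each of them in itself.  Thus $X=X_0$ is
contractible and is locally contractible at $p$.  It is a polyhedron near every
other point, so it is an AR.

For $k\ge1$, the quotient $X/X_k$ is the finite telescope $\eta^{-1}[0,k-1]$ with a
cone attached along its last level.  This is a collapsible $n$-polyhedron.  A
compact $n$-polyhedron that collapses to a polyhedron of smaller dimension
embeds in a product of $n$ trees \cite{MZ13}, and hence in $\R^{2n}$.  The only
nondegenerate point inverse of $X\to X/X_k$ is $X_k$, whose diameter tends to zero.
Therefore $X$ quasi-embeds in $\R^{2n}$.

Finally, identify $H_{n-1}(L_{r_i})$ with $H\otimes E_i$ by sending $z^{(j)}$ to
$z\otimes e_{i,j}$.  By \eqref{eq:matrix} and \eqref{eq:g}, the map $(h_ig_i)_*$ is then
induced by the inclusion $E_i\subseteq E_{i+1}$.  Hence
\[
 H_n(X,X-p)\cong H_{n-1}(T)\cong\varinjlim H\otimes E_i=H\otimes E.
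 \qedhere
\]
\end{proof}

\subsection{Homology classes in the deleted product}

For a map $f:K\to T$, define its cone $\widehat f:cK\to X$ by
\[
 \widehat f(ty)=\varphi_{-\log t}(f(y))\quad(y\in K,\ 0<t\le1),
 \qquad \widehat f(0)=p.
\]
This is a continuous extension of $f$, and $\widehat f^{\,-1}(p)=\{0\}$.  A homotopy of
$f$ induces a homotopy of $\widehat f$.

Let $\iota:K\to T$ be the inclusion of $K\times\{0\}$ at height zero.  All the maps
$g_i$ and $h_i$ are the identity on $K\times\{0\}$, so $\widehat\iota$ is an embedding.
Put
\[
 C=\widehat\iota(cK).
\]
Using the map $\Theta$ of Lemma~\ref{lem:flores}, associate to each $f:K\to T$ the map
\[
 P_f:S^{2n-1}\longrightarrow X\times X,
 \qquad
 P_f(u)=\bigl(\widehat\iota\,\Theta(u),\ \widehat f\,\Theta(-u)\bigr).
\]
That lemma gives $\Theta(u)\ne\Theta(-u)$ on $S^{2n-1}$.  Hence $P_\iota$ is an equivariant
map into $\widetilde X$.  Set
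\[
 \kappa=(P_\iota)_*[S^{2n-1}]\in H_{2n-1}(\widetilde X).
\]

\begin{lemma}[Linearity]\label{lem:linearity}
There is a homomorphism
\[
 \lambda:\Hom\bigl(H,H_{n-1}(X-C)\bigr)\longrightarrow H_{2n-1}(\widetilde X)
\]
with the following property.  For every map $f:K\to X-C$, the image of $P_f$ lies
in $\widetilde X$, and
\[
 (P_f)_*[S^{2n-1}]=\lambda(f_*).
\]
\end{lemma}

\begin{proof}
Put $U=X-\iota(K)$.  Since $\iota(K)$ lies at height zero, the semiflow preserves
$U$ and contracts it.  Thus both boundary maps
\[
 \partial:H_n(cK,K)\longrightarrow H,
 \qquad
 \partial:H_n(U,X-C)\longrightarrow H_{n-1}(X-C)
\]
are isomorphisms.  The set $\iota(K)$ misses $U$, and $C$ misses $X-C$.  Hence
$\Phi(y,x)=(\widehat\iota(y),x)$ defines a map of pairs
\[
 \Phi:(cK,K)\times(U,X-C)\longrightarrow(X\times X,\widetilde X).
\]
Here $(A,A_0)\times(B,B_0)$ denotes the pair
$(A\times B,\,A_0\times B\cup A\times B_0)$.

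By Lemma~\ref{lem:flores}(a), the formula $\omega(u)=(\Theta(u),\Theta(-u))$ defines a map
of pairs
\[
 \omega:(D^{2n},S^{2n-1})\longrightarrow(cK,K)\times(cK,K).
\]
The homology of $(cK,K)$ is free and concentrated in degree $n$.  By the K\"unneth
formula, we can write
\[
 \omega_*[D^{2n}]=\sum_k\alpha_k\times\beta_k,
 \qquad \alpha_k,\beta_k\in H_n(cK,K).
\]
For $\psi:H\to H_{n-1}(X-C)$, define
\[
 \lambda(\psi)=\partial\,\Phi_*\Bigl(\sum_k
 \alpha_k\times\partial^{-1}\psi\,\partial\beta_k\Bigr).
\]
This expression is additive in $\psi$.

If $f$ maps $K$ into $X-C$, then $\widehat f$ is a map of pairs $(cK,K)\to(U,X-C)$, and
it induces $\partial^{-1}f_*\partial$ in degree $n$.  The composite
$\Phi\circ(\id\times\widehat f)\circ\omega$ is a map of pairs
$(D^{2n},S^{2n-1})\to(X\times X,\widetilde X)$ whose restriction to the sphere is $P_f$.
The lemma now follows from naturality of the cross product and of the boundary
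map.
\end{proof}

Let $a_i:K\to X-C$ be the inclusion of $K\times\{1\}$ at height $2i+1$.  The next
lemma uses the pointwise identification made by $h_i$, and not just its effect on
homology.  It is the reason each block consists of two cylinders.

\begin{lemma}[Parallel copies]\label{lem:parallel}
For every $i\ge0$ we have $\lambda\bigl((a_i)_*\bigr)=\kappa$.
\end{lemma}

\begin{proof}
The definition of $h_i$ gives $\varphi_1a_i=\varphi_{2i+2}\iota$.  Thus $a_i$ is homotopic to
$\iota$ in $T$: first use the maps $\varphi_ta_i$, $0\le t\le1$, and then the maps
$\varphi_t\iota$ with $t$ decreasing from $2i+2$ to $0$.  We claim that $P_f$ misses the
diagonal for every map $f$ in this homotopy.

The set $C-p$ is the disjoint union of the rays
\[
 R_y=\{\varphi_t\iota(y):0\le t<\infty\},\qquad y\in K.
\]
For each $f$ in the homotopy, the forward orbit of $f(y)$ meets $C-p$ only in $R_y$.
Suppose that $\widehat\iota\,\Theta(u)=\widehat f\,\Theta(-u)$ for some $u\in S^{2n-1}$.  If the
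common value is $p$, then $\Theta(u)=\Theta(-u)=0$, contrary to
Lemma~\ref{lem:flores}(a).  Otherwise the common value lies in some $R_y$.  Then
$\Theta(u)$ and $\Theta(-u)$ are both positive multiples of $y$, contrary to
Lemma~\ref{lem:flores}(b).  This proves the claim.

It follows that $P_{a_i}$ and $P_\iota$ are homotopic in $\widetilde X$.  Apply
Lemma~\ref{lem:linearity} to $a_i$.
\end{proof}

\begin{proposition}\label{prop:carries}
The space $X$ carries $(E,e)$ in degree $2n-1$.
\end{proposition}

\begin{proof}
For $1\le j\le r_i$, let $b_{i,j}:K\to X-C$ be the inclusion of $K\times\{j\}$ at height
$2i$.  During one unit of time, the semiflow carries $b_{i,j}$ to the restriction of
$g_i$ to $K\times\{j\}$.  That map takes values in the copy of $L^+_{r_{i+1}+1}$ at height
$2i+1$, and both this copy and the homotopy miss $C$.  Likewise, for $l\ge1$, the
semiflow carries the inclusion of $K\times\{l+1\}$ at height $2i+1$ to $b_{i+1,l}$
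without meeting $C$.  Equation \eqref{eq:g} therefore gives
\begin{equation}\label{eq:relation}
 (b_{i,j})_*=m^i_{j0}\,(a_i)_*+\sum_{l=1}^{r_{i+1}}m^i_{jl}\,(b_{i+1,l})_*
\end{equation}
in $\Hom(H,H_{n-1}(X-C))$.

Define $\Lambda_i:E_i\to H_{2n-1}(\widetilde X)$ on the chosen basis by
\[
 \Lambda_i(e)=\kappa,
 \qquad
 \Lambda_i(e_{i,j})=\lambda\bigl((b_{i,j})_*\bigr)\quad(1\le j\le r_i).
\]
Apply $\lambda$ to \eqref{eq:relation}.  By Lemma~\ref{lem:parallel} and
\eqref{eq:matrix}, we obtain
\[
 \Lambda_i(e_{i,j})=\sum_{l=0}^{r_{i+1}}m^i_{jl}\,\Lambda_{i+1}(e_{i+1,l})
 =\Lambda_{i+1}(e_{i,j}).
\]
Hence $\Lambda_{i+1}$ extends $\Lambda_i$.  The union of these maps is a homomorphism
$\Lambda:E\to H_{2n-1}(\widetilde X)$ with $\Lambda(e)=(P_\iota)_*[S^{2n-1}]$, and $P_\iota$ is
equivariant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Construct $X$ from any even marked group, for instance that of
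Example~\ref{ex:triadic}.  By Proposition~\ref{prop:ar} it is an $n$-dimensional
compact AR satisfying (3).  Proposition~\ref{prop:carries} and repeated use of
Proposition~\ref{prop:obstruction}(ii) show that $X\times I^k$ carries $(E,e)$ in degree
$2n+k-1$.  Proposition~\ref{prop:obstruction}(i) gives (2).  In particular, $X$ does
not embed in $\R^{2n}$.

Every neighborhood of $p$ contains some $X_{2i}$.  This is the space obtained by
applying the same construction to the sequence
$E_i\subseteq E_{i+1}\subseteq\cdots$, so it does not embed in $\R^{2n}$ either.  An embedding
of $X$ in a $2n$-manifold would send a neighborhood of $p$ into a chart.  This
proves (1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}(ii)]
By Lemma~\ref{lem:groups} there is an element $a\in A^\flat-2A$.  By
Lemma~\ref{lem:even}, $(\ZZ\oplus A,(2,a))$ is an even marked group.  Use it in the
preceding proof.  The local homology at $p$ is given by Proposition~\ref{prop:ar}.
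\end{proof}

In the range $2m\ge3(n+1)$, a compact $n$-polyhedron that quasi-embeds in $\R^m$ also
embeds there \cite{We67}.  For ARs this implication fails in every codimension
from $2$ to $n$.

\begin{corollary}\label{cor:codimension}
If $n+2\le m\le2n$, there is an $n$-dimensional compact AR that quasi-embeds in
$\R^m$ but does not embed in $\R^m$.
\end{corollary}

\begin{proof}
Let $X$ be the example of dimension $m-n$ from Theorem~\ref{thm:main}, and take
$X\times I^{2n-m}$.
\end{proof}

\subsection{An inverse limit}

To spread the singularity over a whole space, we use a version of the
retained-coordinate criterion of \cite[Proposition~4.1]{Gu26} in which the tracks
are constant in the earlier coordinates.  This case goes back to Guilbault and
Gulbrandsen \cite{GG23}.  We include the short proof.

\begin{proposition}\label{prop:limit}
Let $Y_1\subseteq Y_2\subseteq\cdots$ be compact ARs of dimension at most $n$, with
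retractions $\rho_i:Y_{i+1}\to Y_i$.  Suppose that $\id_{Y_{i+1}}$ is joined to $\rho_i$
by a homotopy $F^i_t$ satisfying $\rho_iF^i_t=\rho_i$.  Then
$Y=\varprojlim(Y_i,\rho_i)$ is a compact AR of dimension at most $n$.
\end{proposition}

\begin{proof}
The inverse limit is a compactum of dimension at most $n$.  Let $\pi_i:Y\to Y_i$
be the projection.  Let $s_i:Y_i\to Y$ be the embedding that sends $y$ to the thread
whose coordinates of index at least $i$ all equal $y$.  Choose a metric on $Y$ in
which the point inverses of $\pi_i$ have diameter at most $2^{-i}$.

The maps $s_{i+1}F^i_t\pi_{i+1}$ form a homotopy from $s_{i+1}\pi_{i+1}$ to $s_i\pi_i$.  They
preserve the $i$-th coordinate, so they are within $2^{-i}$ of the identity.  Fix
$N$.  For each $i\ge N$, run this homotopy during the interval $[2^{N-i-1},2^{N-i}]$,
and use $\id_Y$ at time zero.  The estimate gives continuity at time zero.  We
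obtain a homotopy from $\id_Y$ to $s_N\pi_N$ whose tracks lie in point inverses of
$\pi_N$.  By Hanner's criterion, $Y$ is an ANR.  It is contractible because $Y_N$ is.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:everywhere}]
Let $X$ be the space constructed above, and put $Y_1=X$.  Given $Y_i$ and a point
$y_i\in Y_i$, form $Y_{i+1}$ by attaching a new copy $X^{(i)}$ of $X$, with $p$ identified
to $y_i$.  A one-point union of two compact ARs is an AR.  Let $\rho_i$ send $X^{(i)}$
to $y_i$.  The semiflow on $X^{(i)}$, extended by the identity on $Y_i$, gives the
homotopy required in Proposition~\ref{prop:limit}.

Choose a countable dense subset of each $Y_j$ when that space is constructed.  By a
diagonal enumeration, we can arrange that each point of this subset occurs as
$y_i$ for some $i\ge j$.  The inverse limit $Y$ is a compact AR, and it has dimension
exactly $n$ because it contains $X$.

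A nonempty open subset of $Y$ contains $\pi_j^{-1}(V)$ for some $j$ and some nonempty
open set $V\subseteq Y_j$.  Choose $i\ge j$ with $y_i\in V$.  Then $\pi_j$ sends
$s_{i+1}(X^{(i)})$ to $y_i$.  The open subset therefore contains a copy of $X$, and it
cannot embed in $\R^{2n}$.
\end{proof}

\section{Problems related to the local criterion}\label{sec:problems}

\subsection{Dimensions two and three}

Proposition~\ref{prop:no-torsion} holds for all $n\ge2$.  In dimensions two and three,
the hypothesis of Theorem~\ref{thm:local}(i) thus still forces the van Kampen class
to vanish.  Theorem~\ref{thm:MS-criterion} does not cover these dimensions, and we
do not obtain an embedding there.

\begin{question}
Let $X$ be an $n$-dimensional compact AR, where $n=2$ or $3$, such that no group
$H^{n+1}(X,X-x)$ has an element of order two.  Does $X$ embed in $\R^{2n}$?
\end{question}

\subsection{Local homology of small rank}

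Theorem~\ref{thm:local} decides which local homology groups can obstruct embedding,
up to taking finite powers and adding free summands.  It does not decide this for
each individual group.  The counterexample built from Example~\ref{ex:triadic} has
local homology of rank $2^{n+1}$ at its singular point.

\begin{question}
Let $X$ be an $n$-dimensional compact AR that is a polyhedron away from a point $p$
and does not embed in $\R^{2n}$.  How small can the rank of $H_n(X,X-p)$ be?
\end{question}

\end{document}
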